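\documentclass[12pt]{article}

\usepackage{amssymb,latexsym}
\usepackage[centertags]{amsmath}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\clD}{\overline{\mathbb{D}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Eremenko's conjecture fails for entire functions of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Main results}

Let $f$ be a transcendental entire function, let $f^n$ be its iterates,
and let
\[
I(f)=\{z\in\C\colon f^n(z)\to\infty\}
\]
be its {\em escaping set}. Eremenko \cite{E} proved that the closure of
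$I(f)$ has no bounded components, and suggested that the same is true of
$I(f)$ itself. This statement, known as Eremenko's conjecture, guided much
of transcendental dynamics until Mart\'{\i}-Pete, Rempe and Waterman
\cite{MRW1, MRW2} disproved it. Their functions have infinite order. As far
as we know, the conjecture has remained open for functions of finite order
(see \cite{MRW1, BR} for the background and open questions). We show that
it fails for these functions too.

\begin{thm}\label{thm1}
For every $\rho\in(1,\infty)$, there is an entire function $f$ of order
$\rho$ such that some connected component of $I(f)$ is a single point.
\end{thm}

\begin{cor}\label{cor1}
The function $f$ can be chosen so that the one-point components of $I(f)$
are dense in its Julia set.
\end{cor}

The earlier results on the conjecture for finite order point in the
opposite direction. Rottenfusser, R\"uckert, Rempe and Schleicher
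\cite{RRRS} proved it for all functions of finite order whose set of
singular values is bounded (see also Bara\'nski \cite{Bar}). By
Theorem~\ref{thm1}, the hypothesis on the singular values cannot be
dropped. Rippon and Stallard proved the conjecture for functions of very
slow growth \cite{RS2}, and for real functions of order less than $1/2$
with negative zeros \cite{RS1}. Further functions of finite order with real
zeros were treated in \cite{NRS}. Our construction does not reach the
orders $\rho\le1$, and we leave them open.

The general scheme of the proof is borrowed from \cite{MRW1}, which builds
on \cite{EL, BT}. One surrounds an arc by thinner and thinner unbounded
curves that fall into an attracting basin. One end of the arc escapes,
while its other points keep coming back. In \cite{MRW1} this is done by
making $f$ bounded on the boundaries of infinitely many disjoint domains
and unbounded inside them. By the Denjoy--Carleman--Ahlfors theorem, such a
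function has infinite order. Approximation with control of growth has
produced functions of finite order with prescribed bounded wandering
domains \cite{GP} or with one unbounded wandering domain \cite{EGP}, but
here we must control infinitely many unbounded curves at once.

The way around this obstruction has a parallel in the work of Nazarov and
Sodin \cite{NS}. Where an entire function grows, its argument turns, and
each turn along a circle gives an arc whose image traverses a given sector.
Thus finite order limits the number of components of $\{|f|>1\}$, but leaves
the preimage of every {\em sector} plentiful. We therefore put a whole
sector into the attracting basin, and on the far parts of our curves we
prescribe only the argument of $f$. We take $f=E+g$, where $E$ is a fixed
function of order $\rho$, and $g$, which has smaller order, does all the
approximation on bounded sets. The equidistribution of $\arg E$ lets us
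continue each bounded piece of a curve to infinity so that $f$ maps the
continuation into a sector of our choice. For our $E$ the equidistribution
is explicit, so the area estimates of \cite{NS} are not needed.

\medskip\par\noindent{\sc Organization of the paper.} Section~2 describes
the curves on which we control the argument, states the Main Lemma, and
derives Theorem~\ref{thm1} and Corollary~\ref{cor1} from it. The Main Lemma
is proved in Section~3. The proof uses an approximation lemma, which
involves no dynamics and is established in Section~4.

\medskip\par\noindent{\sc Convention.} The constants implicit in $\lesssim$
and $O(\cdot)$ depend only on the numbers $\rho,\sigma,\kappa,\beta$ fixed
at the start of Section~2. We write $\clD$ for the closed unit disc.

\section{Curves of constant argument and the main lemma}

Fix $\rho>1$. Choose $\sigma>1$ and $\kappa\in(0,1)$ with
$\sigma<\rho-\kappa$, and then $\beta>0$ with
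\begin{equation}\label{eq.beta}
2\beta<\min\Big(\frac{\pi}{2\rho},\ \frac\pi2-\frac{\pi}{2\sigma}\Big)\,.
\end{equation}
Put $\omega=\cot\beta-i$ and $V=\{z\ne0\colon|\arg z|<\beta\}$. Then
$V+V\subset V$, and for $x>0$ the sector $V$ contains the open disc with
centre $x$ and radius $x\sin\beta$.

For $a>0$, define the {\em leaf}
\[
\Lambda(a)=\{a+s\omega\colon s\ge0\}\,\cup\,
\{(a^\rho+it)^{1/\rho}\colon t\ge0\}\,.
\]
We call the first set its {\em stem} and the second its {\em tail}. The
leaves have the following properties.

\medskip\par\noindent 1. {\em The leaves are disjoint and fill the sector
$-\beta<\arg z<\pi/(2\rho)$.} For $z\in\Lambda(a)$ we write $A(z)=a$. Then
$A(2z)=2A(z)$. On the stems, $A$ coincides with the linear function
$\Re z+\cot\beta\,\Im z$. This linear function has norm $1/\sin\beta$ and is
positive on $V$.

\medskip\par\noindent 2. {\em Each leaf is a graph $x=x(y)$,
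$y\in\mathbb R$, with Lipschitz constant at most $\cot\beta$.} Indeed, the
tangent to the tail at $z$ has argument
$\frac\pi2-(\rho-1)\arg z\in(\frac{\pi}{2\rho},\frac\pi2]$. In particular,
the region between two leaves is a union of leaves.

\medskip\par\noindent 3. {\em The set $\Lambda(b)+V$ meets no leaf
$\Lambda(a)$ with $a\le b$, and $\Lambda(b)-V$ meets no leaf $\Lambda(a)$
with $a\ge b$.} This follows from Property~2.

\medskip
The next lemma is the form in which we use the equidistribution of the
argument. Close to any tail there is one that $E+g$ sends to the right and
one that it sends to the left, and these do not depend on the smaller
term $g$.

\begin{lemma}\label{lemma_arg}
Let $0<\eps<1$ and $B\ge1$, and put $r(a)=\eps a^{1-\kappa}$. There are an
entire function $E$ of order $\rho$ and sets
$\cA_+,\cA_-\subset[\frac12,\infty)$ with the following properties.

\smallskip\par\noindent{\rm (a)} $|E|\le\eps$ outside the sector
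$0<\arg z<\pi/\rho$, and $E(R\zeta)\to0$ as $R\to+\infty$, locally uniformly
in the half-plane $\Im\zeta<0$.

\smallskip\par\noindent{\rm (b)} Every interval $[a,a+r(a)]$ with
$a\ge\frac12$ meets both $\cA_+$ and $\cA_-$.

\smallskip\par\noindent{\rm (c)} Let $g$ be an entire function with
$|g(z)|\le B\exp(|z|^{\rho-\kappa})$, and let $a\in\cA_\pm$. Then for every
$z$ on the tail of $\Lambda(a)$ there is $z^*$ on the same tail such that
$|z^*-a|\le r(a)$ and
\[
E(z)+g(z)\in g(z^*)+\eps\clD\pm V\,.
\]
\end{lemma}

\smallskip\par\noindent{\em Proof:} The Mittag-Leffler function
$\cE_\rho(z)=\sum_{n\ge0}z^n/\Gamma(1+n/\rho)$ has order $\rho$. For each
fixed $\gamma\in(\frac{\pi}{2\rho},\frac\pi\rho)$, it satisfies, as
$z\to\infty$,
\begin{equation}\label{eq.ML}
\cE_\rho(z)=
\begin{cases}
\rho\exp(z^\rho)+O(|z|^{-1}), & |\arg z|\le\gamma,\\
O(|z|^{-1}), & \gamma\le|\arg z|\le\pi
\end{cases}
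\end{equation}
(see \cite[Chapter~2]{GO}). Take a large $Y$, and put
\[
E(z)=\frac1{\rho Y}\,\cE_\rho\big(Ye^{-\pi i/(2\rho)}z\big)\,,\qquad
\cA_\pm=\{a\ge\tfrac12\colon \exp(-iY^\rho a^\rho)=\pm1\}\,.
\]
Then (a) follows from \eqref{eq.ML}. Since
$(a+r(a))^\rho-a^\rho\ge\eps a^{\rho-\kappa}\gtrsim\eps$, we get (b) as well.

Let $a\in\cA_\pm$ and $z=(a^\rho+it)^{1/\rho}$. By \eqref{eq.ML},
\[
E(z)=\pm Y^{-1}\exp(Y^\rho t)+O(Y^{-1})\,.
\]
If $|z-a|\le r(a)$, this gives (c) with $z^*=z$. Otherwise we take $z^*=a$.
Since $|dz/dt|\le a^{1-\rho}$, we now have $t\ge\eps a^{\rho-\kappa}$.
Together with $|z|^\rho\le2\max(a^\rho,t)$ and $|z|\ge a\ge\frac12$, this
yields $t\gtrsim\eps|z|^{\rho-\kappa}$. So if $Y$ is large enough in terms of
$\eps$ and $B$, then
\[
Y^{-1}\exp(Y^\rho t)\sin\beta>3B\exp(|z|^{\rho-\kappa})
\ge|g(z)-g(a)|+1\,.
\]
Hence $E(z)+g(z)-g(a)\in\pm V$. \hfill $\Box$

\medskip
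We now describe the sets that the orbit will visit. For $k\ge1$, put
$\delta_k=10^{-k-1}$, $a_k=1+\delta_k$, and
\[
\phi_k(t)=a_k+\frac{\omega}{t+\delta_k}\,,\qquad
T_k=\phi_{k+1}\circ\phi_k^{-1}\,.
\]
As $k\to\infty$, we have $\phi_k(0)\to\infty$, while $\phi_k(t)$ has a finite
limit for every $t\ne0$. For $0\le h<1$, let
\[
U_k(h)=\{z\colon |A(z)-a_k|\le h,\ \Im z\ge-\delta_k^{-1}-h\}\,.
\]
This is a curved half-strip, closed off just below $\phi_k(0)$. Given
$h_k>0$, consider the parallelogram
\[
P_k=U_k(h_k)\cap\{\Im z\le-1\}
\]
with upper corners $\zeta_k^\pm=a_k\pm h_k+\omega$. We choose
$h_k\le\delta_k/10$ one after another, so small that
\begin{equation}\label{eq.h1}
T_k(P_k)\subset W_k:=\{\zeta\colon |A(\zeta)-1|\le\tfrac32\delta_{k+1},\
\Im\zeta\le-\tfrac34\}
\end{equation}
and
\begin{equation}\label{eq.h2}
\begin{gathered}
T_k\big(P_k\cap\partial U_k(h_k)\big)\cap U_{k+1}(3h_{k+1})=\varnothing\,,\\
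\pm\big(A(T_k(\zeta_k^\pm))-a_{k+1}\big)>3h_{k+1}\,.
\end{gathered}
\end{equation}
To see that this is possible, note that
\[
T_k(a_k+u\omega)=a_{k+1}+\frac{u}{1-(\delta_k-\delta_{k+1})u}\,\omega\,.
\]
The fraction is a real M\"obius map that preserves the upper and the lower
half-planes, increases on $[1,\delta_k^{-1}+h_k]$, and takes $\delta_k^{-1}$
to $\delta_{k+1}^{-1}$. This gives \eqref{eq.h1} for small $h_k$. The compact
set $P_k\cap\partial U_k(h_k)$ meets the line $a_k+\mathbb R\omega$ only at
$u=\delta_k^{-1}+h_k$, so its image misses $U_{k+1}(0)$. This gives
\eqref{eq.h2} for small $h_{k+1}$.

Finally, fix $d_k\in(0,\frac14]$ so that
\begin{equation}\label{eq.d}
\phi_k(d_k\clD)\subset P_k\cap U_k(\tfrac12h_k)\,,\qquad
\phi_{k+1}(d_k\clD)\subset U_{k+1}(\tfrac12h_{k+1})\,.
\end{equation}

Here is the Main Lemma. It says that a large copy of $P_k$ is thrown back to
the unit scale and then doubled repeatedly, and that a connected set of
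escaping points cannot leave the corresponding copy of $U_k(h_k)$.

\begin{lemma}\label{lemma_main}
Let $0<\eta_k\le1$, $k\ge1$. There are an entire function $f$ of order $\rho$
and integers $0<j_1<j_2<\dots$ such that the numbers $R_k=2^{j_k}$ satisfy
$R_{k+1}^{-1}\le\eta_k$, and the following holds for every $k$.

\smallskip\par\noindent{\rm (i)} For $\zeta\in P_k$ and $0\le j\le j_{k+1}$,
\[
\big|2^{-j}f^{j+1}(R_k\zeta)-T_k(\zeta)\big|\le\eta_k+2^{-j}\,.
\]

\par\noindent{\rm (ii)} Every connected subset of $I(f)$ that meets
$R_k\phi_k(d_k\clD)$ is contained in $R_kU_k(h_k)$.
\end{lemma}

\medskip\par\noindent{\em Proof of Theorem~\ref{thm1}:} Choose
$\lambda_k>0$ with $\lambda_k\le10^{-k}d_k$ and $\lambda_{k+1}\le\lambda_k/3$.
Let
\[
F_k(\zeta)=R_{k+1}^{-1}f^{j_{k+1}+1}(R_k\zeta)\,,\qquad
\tau_k=\phi_{k+1}^{-1}\circ F_k\circ\phi_k\,.
\]
By (i), $|F_k-T_k|\le2\eta_k$ on $P_k$. We take the $\eta_k$ so small that
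this implies $\Im F_k<0$ on $P_k$ and
\begin{equation}\label{eq.tau}
|\tau_k(t)-t|\le\lambda_k\qquad\text{whenever }\phi_k(t)\in P_k\,.
\end{equation}
By Rouch\'e's theorem, $\tau_k(2\lambda_k\clD)\supset2\lambda_{k+1}\clD$. By
compactness, there are points $t_k\in2\lambda_k\clD$ with
$t_{k+1}=\tau_k(t_k)$ for all $k$. Put $z_0=R_1\phi_1(t_1)$, $n_1=0$ and
$n_{k+1}=n_k+j_{k+1}+1$. Then $f^{n_k}(z_0)=R_k\phi_k(t_k)$. By (i),
\[
|f^n(z_0)|\ge|\phi_{k+1}(t_k)|-2\,,\qquad n_k<n\le n_{k+1}\,.
\]
Since $t_k\to0$, the point $z_0$ escapes.

Let $\cC$ be the component of $I(f)$ that contains $z_0$. By (ii),
\begin{equation}\label{eq.conf}
f^{n_k}(\cC)\subset R_kU_k(h_k)\,,\qquad k\ge1\,.
\end{equation}
It suffices to show that $z_0$ is isolated in $\cC$. Suppose that
$z=R_1\phi_1(s_1)\in\cC$ with $|s_1|\le d_1$, and let $s_{k+1}=\tau_k(s_k)$.

We check by induction that $\phi_k(s_k)\in P_k$. Assume this up to the index
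$k$. Then $|s_{k+1}|\le\frac12$ by \eqref{eq.tau}, so the point
$\zeta=\phi_{k+1}(s_{k+1})$ satisfies
$|\zeta-a_{k+1}|>\frac32|\omega|>|\omega|+h_{k+1}$. This point lies in the
lower half-plane, and in $U_{k+1}(h_{k+1})$ by \eqref{eq.conf}. Hence
$\Im\zeta\le-1$, that is, $\zeta\in P_{k+1}$.

By \eqref{eq.tau}, the sequence $s_k$ has a limit $s$. If $s\ne0$, then
$\phi_{k+1}(s_k)$ is bounded. By (i) with $j=0$, so is $f^{n_k+1}(z)$, which
is impossible because $z$ escapes. Thus $s=0$, and
$|s_k|\le\sum_{i\ge k}\lambda_i\le2\lambda_k$. Cauchy's estimate on $d_k\clD$
gives $|\tau_k'-1|\le2\cdot10^{-k}$ on $2\lambda_k\clD$. Therefore
\[
|s_1-t_1|\,\prod_{i\ge1}(1-2\cdot10^{-i})\le|s_k-t_k|\to0\,,
\]
and $z=z_0$. \hfill $\Box$

\medskip\par\noindent{\em Proof of Corollary~\ref{cor1}:} The same argument,
started at $k=2$, shows that $R_2\phi_2(t_2)$ is a second one-point
component. Both points lie in the Julia set, since a Fatou component that
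meets $I(f)$ is contained in $I(f)$. Every preimage of a one-point component
is again a one-point component. With at most one exception, the backward
orbit of a point of the Julia set is dense in the Julia set \cite{Ber}.
\hfill $\Box$

\section{Proof of the main lemma}

The function $f$ will be close to $-1$ on $S_-$ and to $2z$ on the stems,
where
\[
S_\pm=\{z\colon|\arg(\pm z)|\le2\beta,\ |z|\ge\tfrac12\}\,.
\]
The exceptions are the sets $R_k\Sigma_k$, where
\[
\Sigma_k=\{z\colon|A(z)-a_k|<\tfrac12\delta_k,\ \Im z>-2\delta_k^{-1}\}\,.
\]
There we prescribe $g$ near $R_kX_k$, where
\[
X_k=P_k\cup\Big(\big(\partial U_k(h_k)\cup\partial U_k(2h_k)\big)
\cap\{\Im z\le0\}\Big)\subset\Sigma_k\,.
\]
The compact set $X_k$ has connected complement and two components. One is
the parallelogram $P_k$ with two segments attached at its upper corners, and
the other is an arc that goes around it. The following lemma is proved in
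Section~4.

\begin{lemma}\label{lemma_appr}
{\rm (a)} For every $\eps>0$, there is an entire function $g_0$ of order at
most $\sigma$ such that $|g_0+1|\le\eps/2$ on $S_-$, $|g_0(z)-2z|\le\eps/2$ on
$S_+$, and $g_0(z)-2z\to0$ as $z\to\infty$ in $S_+$.

\smallskip\par\noindent{\rm (b)} Let $\Psi$ be continuous on $X_k$ and
analytic in its interior, and let $\mu>0$. For every sufficiently large $R$,
there is an entire function $p$ such that
\begin{align*}
|p(z)|&\le\mu\exp(|z|^{\rho-\kappa}) && \text{for all } z,\\
|p(z)|&\le\mu\,(1+|z|)^{-1} && \text{for } z\in(S_+\cup S_-)\setminus R\Sigma_k,\\
|p(z)+2z-\Psi(\zeta)|&\le\mu && \text{if }\zeta\in X_k,\ |z-R\zeta|\le R^{1-\kappa}.
\end{align*}
\end{lemma}

Fix a small $\eps>0$. Below it is subjected to finitely many conditions that
involve only $\rho,\sigma,\kappa,\beta$. Put
\[
w_j=\tfrac1{10}\,2^{-\kappa j}\,,\qquad
\mu_k=\eps\,2^{-k-1}\min_{i\le k}\min(\eta_i,h_{i+1})\,.
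\]
Then $\sum_{i\ge k}\mu_i\le2\mu_k\le\eps/2$. Every term $O(\mu_k)$ that appears
below is smaller than $\eta_k$ and than $\frac12h_{k+1}\sin\beta$.

Take $g_0$ from Lemma~\ref{lemma_appr}, choose $B$ with
$|g_0(z)|\le(B-1)\exp(|z|^{\rho-\kappa})$, and take $E$ and $\cA_\pm$ from
Lemma~\ref{lemma_arg}. We shall define
\[
g_k=g_0+p_1+\dots+p_k\,,\qquad f_k=E+g_k\,,
\]
where $p_k$ is given by Lemma~\ref{lemma_appr}(b) with $\mu=\mu_k$,
$R=R_k=2^{j_k}$, and a suitable $\Psi=\Psi_k$. The increasing integers $j_k$
will satisfy
\begin{equation}\label{eq.j}
w_{j_k}\le\delta_k/20\,,\qquad R_k^{-1}\le\mu_k\,,\qquad
R_k^{-\kappa}<h_k/2\,.
\end{equation}

Suppose that $j_i$ and $p_i$ have been chosen for $i<k$. Consider the bands
\[
\Omega_j=\{z\colon|2^{-j}A(z)-1|\le2\delta_{k+1}+w_j\}\,,\qquad j\ge0\,,
\]
and the wider bands $\Omega_j^*$ obtained by writing $2w_j$ in place of
$w_j$. Their dependence on $k$ is suppressed. For every index $i$ for which
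$j_i$ has been or will be chosen, we have
\begin{equation}\label{eq.miss}
\Omega_j^*\cap R_i\Sigma_i=\varnothing\qquad
\text{if } j\ne j_i \text{ or } i\le k\,.
\end{equation}
For $j\ne j_i$ this is clear, since $|2^{-j}A-1|<\frac14$ on $\Omega_j^*$. For
$j=j_i$ and $i\le k$, it follows from
$2\delta_{k+1}+2w_{j_i}<\delta_i/2$.

Hence the function $u(z)=f_{k-1}(z)-2z$ satisfies $|u|\le2\eps$ on
$\Omega_j^*\cap\{\Im z\le0\}$ for all $j$. By Cauchy's estimate in discs of
radius $2^jw_j\sin\beta$,
\begin{equation}\label{eq.der}
|u'|\lesssim\eps\,2^{-(1-\kappa)j}\qquad\text{on the convex set }
D_j=\Omega_j\cap\{\Im z\le-2^{j-2}\}\,.
\end{equation}

\begin{claim}\label{claimA}
There is a function $\psi$, continuous on $W_k$ and analytic in its interior,
such that
\[
|f_{k-1}^j(\psi(\zeta))-2^j\zeta|\le2\eps\,,\qquad\zeta\in W_k\,,\ j\ge0\,.
\]
\end{claim}

\smallskip\par\noindent{\em Proof:} For $\zeta\in W_k$, the disc
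$2^j\zeta+2\eps\clD$ lies in $D_j$. By \eqref{eq.der}, the map
\[
(\xi_j)_{j\ge0}\mapsto
\big(\tfrac12\xi_{j+1}-\tfrac12u(2^j\zeta+\xi_j)\big)_{j\ge0}
\]
sends the ball $\sup_j|\xi_j|\le2\eps$ into itself and has Lipschitz constant
at most $\frac34$. Its fixed point is a uniform limit of sequences that
depend analytically on $\zeta$. For the fixed point, $2^j\zeta+\xi_j$ is an
orbit of $f_{k-1}$. Put $\psi(\zeta)=\zeta+\xi_0$. \hfill $\Box$

\medskip
Now define $\Psi_k$ on $X_k$ by
\[
\Psi_k(\zeta)=
\begin{cases}
-1, & \zeta\in\partial U_k(2h_k),\\
\psi(T_k(\zeta)), & \zeta\in P_k,\\
\psi(T_k(\zeta_k^\pm))\pm L(1-s), & \zeta=a_k\pm h_k+s\omega,\ 0\le s\le1.
\end{cases}
\]
Here $L>0$ is so large that in the last case
\begin{equation}\label{eq.L}
\Psi_k(\zeta)\in\pm(3+V)\qquad\text{for } s\le\tfrac12\,.
\end{equation}
Choose $j_k$ so large that Lemma~\ref{lemma_appr}(b) applies, \eqref{eq.j}
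holds, and for $\zeta\in X_k$ and $|z-R_k\zeta|\le R_k^{1-\kappa}$ we have
\[
z\in S_+\cap R_k\Sigma_k\,,\qquad |g_{k-1}(z)-2z|\le\mu_k\,,
\]
and also $|E(z)|\le\mu_k$ if $\Im\zeta\le-\frac12$. This defines $p_k$ and
completes the induction.

The limit $g=\lim g_k$ is entire and $|g(z)|\le B\exp(|z|^{\rho-\kappa})$. So
$f=E+g$ has order $\rho$, and Lemma~\ref{lemma_arg}(c) applies to it. By
construction,
\begin{equation}\label{eq.g}
|g+1|\le\eps\ \text{ on } S_-\,,\qquad
|g(z)-2z|\le\eps\ \text{ on } S_+\setminus\bigcup_iR_i\Sigma_i\,.
\end{equation}
The sets $R_i\Sigma_i$ are pairwise disjoint. Therefore, for $\zeta\in X_k$
and $|z-R_k\zeta|\le R_k^{1-\kappa}$,
\begin{equation}\label{eq.Psi}
\begin{aligned}
g(z)&=\Psi_k(\zeta)+O(\mu_k)\,,\\
f(z)&=\Psi_k(\zeta)+O(\mu_k)\quad\text{if }\Im\zeta\le-\tfrac12\,.
\end{aligned}
\end{equation}

It remains to verify (i) and (ii). We fix $k$ and keep the notation
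$\Omega_j$, $D_j$, $\psi$ of the $k$-th step.

\begin{claim}\label{claimB}
Let $\zeta\in W_k$, $\Im z\le-\frac12$ and $0\le n\le j_{k+1}$. Suppose that
$f^j(z)\in\Omega_j$ for $0\le j<n$. Then $\Im f^n(z)\le-2^{n-2}$, and
\[
\big|2^{-n}f^n(z)-\zeta-\theta\cdot(z-\psi(\zeta))\big|
\le2^{1-n}\eps+O(\mu_k)
\]
for some $\theta\in\C$ with $|\theta-1|\lesssim\eps$.
\end{claim}

\smallskip\par\noindent{\em Proof:} For $j<j_{k+1}$, the band $\Omega_j$
misses all the sets $R_i\Sigma_i$ by \eqref{eq.miss}. So on its part in the
lower half-plane, $|f(z)-2z|\le2\eps$ and $|f-f_{k-1}|\le2\mu_k$. The first
bound gives $\Im f^j(z)\le-2^{j-1}+2^{j+1}\eps\le-2^{j-2}$ for $j\le n$. Thus,
for $j<n$, both $f^j(z)$ and $f_{k-1}^j(\psi(\zeta))$ lie in $D_j$. By
\eqref{eq.der}, their differences $v_j$ satisfy
\[
v_{j+1}=2\theta_jv_j+O(\mu_k)\,,\qquad
|\theta_j-1|\lesssim\eps\,2^{-(1-\kappa)j}\,.
\]
Hence $2^{-n}v_n=\theta v_0+O(\mu_k)$ with $\theta=\prod_{j<n}\theta_j$. Now
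apply Claim~\ref{claimA}. \hfill $\Box$

\medskip
Let $\zeta\in P_k$. By \eqref{eq.Psi}, the point $z=f(R_k\zeta)$ equals
$\psi(T_k(\zeta))+O(\mu_k)$. By \eqref{eq.h1}, Claim~\ref{claimB} and
induction on $n$, we get, for $0\le n\le j_{k+1}$,
\begin{gather}
|2^{-n}f^{n+1}(R_k\zeta)-T_k(\zeta)|\le2^{1-n}\eps+O(\mu_k)\,,\label{eq.i}\\
|2^{-n}A(f^{n+1}(R_k\zeta))-1|\le2\delta_{k+1}+w_{n+1}\,.\label{eq.in}
\end{gather}
Indeed, \eqref{eq.i} implies \eqref{eq.in}, which puts $f^n(z)$ in $\Omega_n$
and allows the next step. This proves (i).

For (ii), we adjust the sides of $R_kU_k(h)$, where $h=h_k$ or $h=2h_k$. By
Lemma~\ref{lemma_arg}(b), we can move the abscissae $R_k(a_k\pm h)$ towards
each other by at most $2\eps R_k^{1-\kappa}$ to points $a^\pm$, each lying in
whichever of the sets $\cA_+$, $\cA_-$ we like. We call
\[
\widetilde U=\{z\colon a^-\le A(z)\le a^+,\ \Im z\ge-R_k(\delta_k^{-1}+h)\}
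\]
an {\em adjusted copy} of $R_kU_k(h)$. By \eqref{eq.j},
$R_kU_k(h/2)\subset\widetilde U\subset R_kU_k(h)$. Every
$z\in\partial\widetilde U$ with $\Im z\le0$ is within $R_k^{1-\kappa}$ of a
point $R_k\zeta$ with the same imaginary part, where
$\zeta\in X_k\cap\partial U_k(h)$. The points $z^*$ that
Lemma~\ref{lemma_arg}(c) gives for the two tails are within $R_k^{1-\kappa}$
of $R_k(a_k\pm h)$. So \eqref{eq.Psi} applies at all these points.

\begin{claim}\label{claimC}
For every $k$, a connected subset of $I(f)$ that meets $R_kU_k(h_k)$ is
contained in $R_kU_k(2h_k)$.
\end{claim}

\smallskip\par\noindent{\em Proof:} By \eqref{eq.beta}, $|E|\le\eps$ on $S_-$.
So $f(S_-)\subset-1+2\eps\clD\subset S_-$, and no point of $S_-$ escapes. Take
an adjusted copy $\widetilde U$ of $R_kU_k(2h_k)$ with both $a^\pm\in\cA_-$.
On the part of $\partial\widetilde U$ in the lower half-plane,
$f=-1+O(\eps)$. On the two tails, $f(z)\in-1+O(\eps)-V$ by
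Lemma~\ref{lemma_arg}(c). Thus
$f(\partial\widetilde U)\subset-\frac12-V\subset S_-$, and
$\partial\widetilde U$ misses $I(f)$. \hfill $\Box$

\medskip
From now on, $\cC$ is a connected subset of $I(f)$ that contains a point
$R_k\phi_k(t)$ with $|t|\le d_k$. By \eqref{eq.d} and \eqref{eq.i}, the set
$f^{j_{k+1}+1}(\cC)$ meets $R_{k+1}U_{k+1}(h_{k+1})$. By Claim~\ref{claimC},
\begin{equation}\label{eq.end}
f^{j_{k+1}+1}(\cC)\subset R_{k+1}U_{k+1}(2h_{k+1})\subset\Omega_{j_{k+1}}\,.
\end{equation}
We carry this information back to the earlier iterates.

\begin{claim}\label{claimD}
We have $f^{j+1}(\cC)\subset\Omega_j$ for $0\le j\le j_{k+1}$.
\end{claim}

\smallskip\par\noindent{\em Proof:} We use downward induction, starting from
\eqref{eq.end}. Let $j<j_{k+1}$, and suppose that
$f^{j+2}(\cC)\subset\Omega_{j+1}$. Write
\[
\Omega_{j+1}=\{b^-\le A\le b^+\}\,,\qquad
\Delta=2^j(w_j-w_{j+1})\gtrsim2^{(1-\kappa)j}\,.
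\]
Then $\Omega_j=\{\frac12b^--\Delta\le A\le\frac12b^++\Delta\}$, and
$r(a)\lesssim\eps\Delta$ for $a\le2^{j+1}$. By Lemma~\ref{lemma_arg}(b), there
are $a^\pm\in\cA_\pm$ with
\[
\tfrac12\Delta\le\pm(a^\pm-\tfrac12b^\pm)\le\Delta\,.
\]
The leaves $\Lambda(a^\pm)$ lie in $\Omega_j$, so they miss all the sets
$R_i\Sigma_i$. By \eqref{eq.g} and Lemma~\ref{lemma_arg}, for
$z\in\Lambda(a^\pm)$ we have
\begin{align*}
f(z)&=2z+O(\eps) && \text{on the stem},\\
f(z)&\in2a^\pm+O(\eps\Delta)\pm V && \text{on the tail}.
\end{align*}
In the first case, $2z$ is a point of $\Lambda(b^\pm)$ shifted by
$2a^\pm-b^\pm$. Since $\pm(2a^\pm-b^\pm)\ge\Delta$, in both cases
$f(z)\in\Lambda(b^\pm)\pm V$. By Property~3, $f(z)\notin\Omega_{j+1}$.

So the connected set $f^{j+1}(\cC)$ misses both leaves $\Lambda(a^\pm)$. By
\eqref{eq.in}, it has a point between them. Hence it lies between them.
\hfill $\Box$

\medskip
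We can now finish the proof of (ii). Take an adjusted copy $\widetilde U$ of
$R_kU_k(h_k)$ with $a^+\in\cA_+$ and $a^-\in\cA_-$. By \eqref{eq.d}, the set
$\cC$ meets $\widetilde U$, so it is enough to show that $\cC$ misses
$\partial\widetilde U$. Suppose that $z\in\cC\cap\partial\widetilde U$.

If $\Im z\ge-\frac12R_k$, then $z\in\Lambda(a^\pm)$ for one of the two signs.
By \eqref{eq.L}, \eqref{eq.Psi} and Lemma~\ref{lemma_arg}, we have
$f(z)\in\pm(2+V)$. These two sectors miss $\Omega_0$ by Property~3, which
contradicts Claim~\ref{claimD}.

If $\Im z<-\frac12R_k$, then \eqref{eq.Psi} and the definition of $\Psi_k$
give
\[
f(z)=\psi(T_k(\zeta))+x+O(\mu_k)\,,
\]
where $\zeta\in P_k\cap\partial U_k(h_k)$, and either $x=0$, or
$\zeta=\zeta_k^\pm$ and $\pm x>0$. In particular, $\Im f(z)\le-\frac12$. By
Claims~\ref{claimD} and~\ref{claimB}, the point
$\zeta'=R_{k+1}^{-1}f^{j_{k+1}+1}(z)$ lies in the lower half-plane, and
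\[
\zeta'=T_k(\zeta)+\theta x+O(\mu_k)\,,\qquad\theta\in V\,.
\]
If $x=0$, the first condition in \eqref{eq.h2} shows that
$\zeta'\notin U_{k+1}(2h_{k+1})$. If $\pm x>0$, the second condition in
\eqref{eq.h2} and Property~1 show that
$\pm(A(\zeta')-a_{k+1})>2h_{k+1}$. Both conclusions contradict
\eqref{eq.end}. The main lemma is proved. \hfill $\Box$

\section{Approximation by functions of smaller order}

This section contains the proof of Lemma~\ref{lemma_appr}. The use of
Mittag-Leffler functions to remove poles is classical. For the theorems of
Runge and Mergelyan, see \cite{Ga}. Put
\[
G(z)=\cE_\sigma(-iz)\,,\qquad
Z=\C\setminus\{2\beta<\arg z<\pi-2\beta,\ |z|>\tfrac12\}\,.
\]
The function $G$ has order $\sigma$. By \eqref{eq.beta} and \eqref{eq.ML}, it
is $O((1+|z|)^{-1})$ on $Z$ and is unbounded on the positive imaginary axis.

To prove (a), note that $G(x)G(-x)=|G(x)|^2$ for real $x$. Let
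\[
H(z)=c\int_{-\infty}^z\big(G(v)G(-v)\big)^2\,dv\,,
\]
where $c$ is chosen so that $H(+\infty)=1$. Then $H(z)=O(|z|^{-3})$ on $S_-$
and $H(z)=1+O(|z|^{-3})$ on $S_+$. The function $g_0(z)=(2z+1)H(Nz)-1$ has the
required properties when $N$ is large.

We turn to (b). Below, $C$ denotes constants that may depend on $k$, $\Psi$
and $\mu$, but not on $R$. Enclose the two components of $X_k$ in the
interiors of two disjoint closed polygons contained in $\Sigma_k$. Let $X'$ be
the union of these polygons, and put
\[
K=(Z\setminus\Sigma_k)\cup X'\,.
\]
Since $2\beta<\pi/(2\rho)$, the tails that lie in $\Sigma_k$ leave $Z$. Hence
the complement of $K$ is connected. Choose $b$ with $|G(b)|>\sup_K|G|$. Apply
Runge's theorem on the Riemann sphere to the compact set $K\cup\{\infty\}$. It
gives a polynomial $Q$ with $Q(0)=0$ such that $Q(1/(z-b))$ is within
$\frac1{50}$ of the indicator function of $X'$ on $K$. For large $N$, the
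entire function
\[
\chi(z)=Q\Big(\frac{1-(G(z)/G(b))^N}{z-b}\Big)
\]
has order at most $\sigma$ and satisfies
\begin{equation}\label{eq.chi}
|\chi-1|\le\tfrac1{20}\ \text{ on } X'\,,\qquad
|\chi(z)|\le\min\Big(\tfrac1{20},\,\frac{C}{1+|z|}\Big)\
\text{ on } Z\setminus\Sigma_k\,.
\end{equation}

To improve the accuracy, we compose $\chi$ with the iterates $q^n$ of the
polynomial $q(v)=3v^2-2v^3$. We have $1-q(v)=q(1-v)$, and
\begin{equation}\label{eq.q}
|q^n(v)|\le(4|v|)^{2^n}\ \text{ for } |v|\le\tfrac14\,,\qquad
|q^n(v)|\le\big(3\max(1,|v|)\big)^{3^n}\ \text{ for all } v\,.
\end{equation}
By Mergelyan's theorem, there is a polynomial $\Phi$ with
$|\Phi-\Psi|\le\mu/3$ on $X_k$. Given a large $R$, choose $n$ so that $m=2^n$
lies between $\log^2R$ and $2\log^2R$, and put
\[
p(z)=\big(\Phi(z/R)-2z\big)\,q^n\big(\chi(z/R)\big)\,.
\]

If $\zeta\in X_k$ and $|z-R\zeta|\le R^{1-\kappa}$, then $z/R\in X'$ and
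$|\Phi(z/R)-\Phi(\zeta)|\le\mu/3$, provided that $R$ is large. By
\eqref{eq.chi} and \eqref{eq.q},
\[
|p(z)+2z-\Phi(z/R)|\le CR\,5^{-m}\le\mu/3\,.
\]
This is the third required estimate.

If $z/R\in Z\setminus\Sigma_k$, let $D=\max(\deg\Phi,1)$. We use the decay in
\eqref{eq.chi} for $D+1$ of the $m$ factors $4|\chi|$, and the bound $\frac15$
for the others. This gives
\[
|p(z)|\le\frac{CR\,5^{-m}}{1+|z|/R}\le\frac{CR^2\,5^{-m}}{1+|z|}
\le\frac{\mu}{1+|z|}\,.
\]
This is the second estimate. Since $\frac12\clD\subset Z\setminus\Sigma_k$, it
also gives the first one for $|z|\le R/2$. For $|z|\ge R/2$, we use
\eqref{eq.q} and $3^n\le m^2$ to get
\[
\log|p(z)|\le C(\log R)^4\,(|z|/R)^{\rho-\kappa}
\le|z|^{\rho-\kappa}+\log\mu
\]
when $R$ is large. \hfill $\Box$

\end{document}
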